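\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\parskip \medskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem-non}{Theorem}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Free Energy Wells in the\\ Quantum Adiabatic Algorithm for Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
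\maketitle

\begin{abstract}
In 2000, Childs, Farhi, Goldstone and Gutmann proposed a quantum adiabatic algorithm for finding the largest clique of the random graph $G(n,1/2)$. Their simulations suggested a quadratic runtime, and they left the asymptotic behavior open. We prove that the algorithm needs time $n^{(1-o(1))\log_2 n}$, which is the square of the cost of listing all cliques classically. Below this time its success probability is superpolynomially small, for every monotone schedule, including schedules tuned to the graph. The same method shows that the algorithm misses cliques that the greedy algorithm finds, and that it fails on planted cliques of size $n^\alpha$ for every $\alpha<1$. These results follow from one deterministic theorem: on any weighted graph with small codegree deviations, the algorithm cannot find a dense $k$-set faster than unstructured Grover search, up to a factor $n^{o(k)}$. The proof adapts the free energy wells that Ben Arous, Wein and Zadik used against Markov chains in sparse PCA. It also yields a correspondingly small spectral gap.
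\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

\subsection{The Model}\label{sec:model}

Let $G\sim G(n,1/2,K)$ be a uniformly random graph on $[n]$ in which a uniformly random set of $K$ vertices has been turned into a clique. The case $K=0$ is the ordinary random graph $G(n,1/2)$. The task is to find a clique of a given size $k$.

The algorithm of Childs, Farhi, Goldstone and Gutmann \cite{CFGG} works in the Hilbert space spanned by the $k$-subsets of $[n]$. Let $A$ be the adjacency matrix of the Johnson graph, in which two $k$-sets are neighbors if they differ by exchanging one vertex. Let $C$ be the diagonal operator that counts the non-adjacent pairs of $G$ inside a $k$-set, and put
\[
\widehat H(\sigma)=-(1-\sigma)A+\sigma C,\qquad 0\le\sigma\le1 .
\]
A \emph{schedule of duration $T$} is a nondecreasing Lipschitz function $\sigma:[0,T]\to[0,1]$ with $\sigma(0)=0$ and $\sigma(T)=1$. The algorithm starts from the uniform superposition $\psi_0$, evolves by $\mathrm i\,\partial_t\psi_t=\widehat H(\sigma(t))\psi_t$, and measures $\psi_T$ to obtain a $k$-set. If a $k$-clique exists and $\sigma(t)=t/T$ with $T$ large enough, the adiabatic theorem guarantees that the output is likely to be one.

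\subsection{Our Contributions}

Simulations with $n\le18$ led the authors of \cite{CFGG} to observe that a runtime quadratic in $n$ appeared to suffice. If this persisted, it would give an efficient quantum solution to Karp's problem \cite{Karp} of finding large cliques in $G(n,1/2)$.

\begin{question}[\cite{CFGG}]\label{q}
How does the runtime of this algorithm on $G(n,1/2)$ grow as $n\to\infty$? In particular, is it polynomial?
\end{question}

We show that it is not polynomial. The relevant scale is
\begin{equation}\label{eq:q}
q:=\max\Big\{2^{-\binom k2},\ (K/n)^k\Big\},
\end{equation}
which approximates, to leading order in the exponent, the chance that a random $k$-set is a clique.

\begin{theorem-non}\emph{(Main result, informal)}
Suppose that $k=\Omega(\log n)$, $k=o(n)$ and $K\le n^{1-\Omega(1)}$. With high probability over $G$, every schedule of duration at most $q^{-1/2+\eps}$ outputs a $k$-clique with probability $n^{-\omega(1)}$. Every schedule of duration $n^{o(k)}$ outputs a set of edge density at most $\frac12+o(1)$, except with probability $n^{-\omega(1)}$.
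\end{theorem-non}

The schedule may depend on $G$, and it may be arbitrarily fast in places, so that non-adiabatic runs are covered. Three cases are worth recording.
\begin{itemize}
\item For the largest clique of $G(n,1/2)$ we have $k\sim2\log_2n$, and the lower bound is $n^{(1-o(1))\log_2n}$. This answers Question~\ref{q} in the negative.
\item For $k=\frac12\log_2n$, say, the lower bound is still $n^{\Omega(\log n)}$, although such cliques are easy to find classically.
\item For a planted clique with $k=K=n^\alpha$ and any $0<\alpha<1$, the lower bound is $\exp\big((\frac{1-\alpha}2-o(1))n^\alpha\log n\big)$. Choosing a smaller $k=\Omega(\log n)$ never brings it below $n^{\Omega(\log n)}$.
\end{itemize}

\begin{remark}\label{rem:tight}
Grover search ignores the structure of $G$ and takes about $q^{-1/2}$ steps. Our result therefore says that the adiabatic algorithm gains essentially nothing from that structure. In the deterministic form of the result (Theorem~\ref{thm:main}), the exponent $1/2$ cannot be increased; see Appendix~\ref{app:tight}. We do not claim that some schedule attains the Grover time on $G(n,1/2)$ itself.
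\end{remark}

\subsection{Prior Work: Algorithms and Lower Bounds}

The following algorithms serve as benchmarks.
\begin{itemize}
\item {\bf Greedy}: adding vertices one at a time gives a clique of size $(1+o(1))\log_2n$ in $G(n,1/2)$ \cite{GM}.
\item {\bf Enumeration}: $G(n,1/2)$ has $\sum_j\binom nj2^{-\binom j2}\le n^{(1/2+o(1))\log_2n}$ cliques in expectation. All of them can be listed in that time.
\item {\bf Spectral methods}: a planted clique with $K=\Omega(\sqrt n)$ can be found in polynomial time \cite{AKS}. For recent work on quantum approaches to planted cliques, see \cite{HDK}.
\item {\bf Grover search}: a set of relative size $p$ can be hit in $O(p^{-1/2})$ steps \cite{BHMT}.
\end{itemize}

\paragraph{Lower bounds.}
Jerrum \cite{Jerrum} showed that the Metropolis process needs superpolynomial time to find large cliques from some initial state. Chen, Mossel and Zadik \cite{CMZ} extended this to all planted sizes $n^\alpha$ and, for most temperatures, to the empty initial state. Gamarnik and Zadik \cite{GZ} studied the landscape of dense $k$-sets and the role of the parameter $k$.

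For the adiabatic algorithm \cite{FGGS}, the long-time lower bounds that we know of concern specially designed cost functions \cite{vDMV,Reichardt} or unstructured ones, such as the random energy model \cite{AW}. Bounds for natural problems on sparse graphs have relied on locality, and stop at time or depth $O(\log n)$ \cite{FGG,MKB}. There is also a large non-rigorous literature that predicts failure through first-order transitions or localization \cite{JKKM,AKR,BFKSZ}. On the other hand, there are oracle problems on which adiabatic optimization is far faster than every classical algorithm \cite{Zheng}. To our knowledge, no superpolynomial lower bound was known for the algorithm of \cite{CFGG} on random graphs, for any $k$.

\paragraph{Comparison to \cite{FGGN}.}
The earlier result closest in form to ours is due to Farhi, Goldstone, Gutmann and Nagaj. They prove a Grover-type lower bound when the initial Hamiltonian is a rank-one projector, and also when the values of the cost function are randomly permuted. In both cases the structure of the problem has been hidden from the algorithm. Here the initial Hamiltonian makes local moves and the cost has pairwise interactions, which is enough for classical local search to beat Grover search by a wide margin.

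\subsection{Free Energy Wells}

Our starting point is the work of Ben Arous, Wein and Zadik \cite{BWZ} on sparse PCA, which builds on \cite{BGJ,GZ}. They study Markov chains on the same Johnson graph. At intermediate overlap with the signal, the entropy that a chain must give up exceeds the energy that it gains. This creates a free energy well for all temperatures and a wide range of sparsities. The depth of the well is bounded by counting, and it gives the exponent of a hitting time lower bound.

We follow the same plan, with the schedule parameter in the role of temperature and kinetic energy in the role of entropy. Two changes are needed. First, $G(n,1/2)$ has no planted signal with which to measure overlap. We use instead the logarithm of a smoothed likelihood ratio for the event that a set is dense. Second, a unitary evolution has no stationary measure with which to compare. We use instead the approximate monotonicity of the energy along the schedule, and this lets us treat the actual initial state of the algorithm.

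Several other ideas are borrowed. The picture of a system that remains in a metastable state past a first-order transition comes from physics \cite{JKKM,BS}. Monotonicity of the \emph{mean} energy was used in \cite{Callison}. Exponential weights in forbidden regions go back to \cite{CT,Agmon}, and energy barriers have recently been used to localize many-body eigenstates \cite{YNL}. Conjugation by $e^{\theta H}$ to bound energy transitions appears in \cite{AKL}. Counting $4$-cycles to detect structure is standard in the theory of quasirandom graphs \cite{CGW}.

\subsection*{Notation}
Logarithms are natural unless a base is shown. For operators, $\|\cdot\|$ is the operator norm, $\preceq$ is the semidefinite order, and $\Re M=(M+M^*)/2$. Functions are identified with diagonal operators and scalars with multiples of the identity. We write $\one\{H\le\lambda\}$ for a spectral projection. We often use that $\|M\|\le\|M'\|$ whenever $|M_{xy}|\le M'_{xy}$ for all entries. A quantity is \emph{negligible} if, for every fixed $L$, it is at most $e^{-Lk}$ for all large $n$. For example, $n^{-ck}$ is negligible for any constant $c>0$. An event holds \emph{with high probability} if its probability tends to $1$.

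\section{Preliminaries}

\subsection{Normalization}\label{sec:norm}

Let $W$ be a symmetric $n\times n$ matrix with zero diagonal and entries in $[-1,1]$. For a graph, $W$ is $+1$ on edges and $-1$ on non-edges. For $U\subseteq[n]$ let $S(U)=\sum_{y,y'\in U}W_{yy'}$.

It is convenient to label the elements of a $k$-set. Let $\Omega$ be the set of tuples $x=(x_1,\dots,x_k)$ of distinct vertices, and let $N=n-k+1$. Let $P_i$ be the orthogonal projection on $\ell^2(\Omega)$ that averages a function over the $N$ possible values of $x_i$, with the other coordinates held fixed. Define
\[
B=\frac1k\sum_{i=1}^kP_i,\qquad D=1-B,\qquad V(x)=\frac1{k^2}\sum_{i\ne j}W_{x_ix_j},
\]
and
\begin{equation}\label{eq:H}
H(s)=(1-s)D-sV,\qquad0\le s\le1 .
\end{equation}
We call $D$ the kinetic energy and $V$ the density. We have $0\preceq B\preceq1$, $|V|\le1$, $\|H(s)\|\le1$ and $D\psi_0=0$.

The symmetric functions on $\Omega$ form a subspace that contains $\psi_0$ and is invariant under $H(s)$. We identify it with the functions on $k$-sets. On this subspace $A=kNB-k$, and for a graph $C=(k(k-1)-k^2V)/4$. Hence, up to an additive scalar,
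\[
\widehat H(\sigma)=\lambda H(s),\qquad\lambda=(1-\sigma)kN+\sigma k^2/4\le n^2,\qquad s=\frac{\sigma k^2}{4\lambda},
\]
and $s$ increases with $\sigma$. After a change of time, a schedule of duration $T$ for $\widehat H$ becomes a schedule of duration at most $n^2T$ for $H$. We work with $H$ from now on.

\subsection{Coherence and Dense Sets}

The \emph{coherence} of $W$ is $\tau=\frac1n\max_{y\ne y'}|(W^2)_{yy'}|$. For a graph, small coherence means that any two vertices have the same adjacency to about half of the other vertices.

\begin{assumption}\label{ass}
As $n\to\infty$ we have $k\to\infty$, $k/n\to0$ and $\tau\to0$.
\end{assumption}

All $o(1)$ terms below depend only on fixed constants and on the rates in Assumption~\ref{ass}. In particular they are uniform over schedules.

\begin{definition}
For $0<r<1$, let $\cT_r$ be the family of $k$-sets that contain a subset $U$ with $S(U)>rk|U|$. Let $p_r=|\cT_r|/\binom nk$. We also view $\cT_r$ as a subset of $\Omega$.
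\end{definition}

Every $k$-set of density $V>r$ lies in $\cT_r$. For a graph and $r$ near $1$, the members of $\cT_r$ are nearly cliques.

\subsection{Free Energy Wells}\label{sec:well}

Fix $r$ with $p:=p_r>0$, write $\cT=\cT_r$, and let $X$ be uniform on $\Omega$. For $I\subseteq[k]$ put $\Lambda_I(x)=\Pr\{X\in\cT\mid X_I=x_I\}/p$. With $\rho=1/\log n$, define
\begin{equation}\label{eq:w}
w(x)^2=\sum_{I\subseteq[k]}\rho^{|I|}\Lambda_I(x),\qquad u(x)=\log w(x).
\end{equation}
Both functions are symmetric, and $u\ge0$ because $\Lambda_\emptyset=1$. The function $u$ is our substitute for overlap. It is large when some part of $x$ makes it much more likely that a random completion lies in $\cT$.

\begin{definition}
Let $u_0<u_1$ and $0<\delta\le1/4$. We say that $H$ has a \emph{$\delta$-well between $u_0$ and $u_1$} if
\begin{equation}\label{eq:well}
H\succeq4\delta\,\one\{u>u_0\}-\one\{u\ge u_1\}-\delta/2 .
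\end{equation}
Its \emph{depth} is $\Delta=u_1-u_0$.
\end{definition}

In this situation a state of energy at most $2\delta$ can pass from $\{u\le u_0\}$ to $\{u\ge u_1\}$ only by tunneling. We will see that this takes time of order at least $e^{\Delta}$.

\section{Main Results}

\subsection{Overview}

Our main theorem is deterministic.

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds, and fix $r,\eps\in(0,1)$. For every schedule for $H$ whose duration satisfies
\begin{equation}\label{eq:T}
1+T\le n^{-\eps k}\,p_r^{-1/2},
\end{equation}
the probability that the output has density $V\ge r+2\eps$ is negligible.
\end{theorem}

The same well forces an avoided crossing. Let $\mathrm{gap}(s)$ be the difference between the two lowest eigenvalues of $H(s)$ on the functions on $k$-sets.

\begin{theorem}\label{thm:gap}
Suppose that Assumption~\ref{ass} holds, and fix $r,\eps\in(0,1)$. Suppose that $n^{\eps k}p_r^{1/2}\le1$ and that some $k$-set has density at least $r+2\eps$. Then for large $n$ there is $s\le1/(1+r+\eps)$ with $\mathrm{gap}(s)\le n^{\eps k}p_r^{1/2}$.
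\end{theorem}

This value of $s$ is bounded away from $1$, so the small gap is not an artifact of degeneracy at the end of the path.

\subsection{Proof Techniques}

Put $s_*=1/(1+r+\eps)$. The proof of Theorem~\ref{thm:main} has three steps.
\begin{itemize}
\item[(1)] {\bf The energy stays low.} We show that $H'(s)\preceq o(1)$. Since the initial energy is $0$, the energy remains below any positive constant, except with negligible probability.
\item[(2)] {\bf The state stays in the well.} Raising $u$ costs kinetic energy. Outside $\cT_r$, the density can repay at most $r$ times that cost. This gives a well of depth nearly $\frac12\log(1/p_r)$ for all $s\le s_*$. Under \eqref{eq:T}, the state has not escaped by the time $s=s_*$.
\item[(3)] {\bf After $s_*$ it is too late.} The operator $\frac{1-s}sB+V$ decreases along the schedule and equals $V$ at the end. By step (2), its value at $s_*$ is essentially at most $r+\eps$.
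\end{itemize}
Steps (1) and (3) need tail bounds of the form $e^{-Lk}$ for \emph{every} constant $L$. The usual commutator expansion gives them only for small $L$, which is merely polynomial in $n$ when $k=\Theta(\log n)$. Lemma~\ref{lem:loc} removes this restriction by a bootstrap based on the three-lines theorem.

\subsection{Random Graphs}

In the next two statements, fix $c>0$, let $K\le n^{1-c}$, and let $k_{\max}=o(n)$. Durations and gaps refer to the original Hamiltonian $\widehat H$. The conclusions hold with high probability over $G\sim G(n,1/2,K)$, simultaneously for all $k$ with $c\log n\le k\le k_{\max}$ and all schedules. For these $k$, a negligible quantity is $n^{-\omega(1)}$.

\begin{corollary}\label{cor:clique}
Fix $0<\eps<1/2$ and let $q$ be as in \eqref{eq:q}. If $T\le q^{-1/2+\eps}$, then the probability of outputting a $k$-clique is negligible. If $G$ has a $k$-clique, then $\widehat H(\sigma)$ has spectral gap at most $q^{1/2-\eps}$ at some $\sigma<1$.
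\end{corollary}

\begin{corollary}\label{cor:dense}
For every $0<\eta<1/2$ there is $c_1=c_1(c,\eta)>0$ such that, if $T\le n^{c_1k}$, then the probability of outputting a set of edge density at least $\frac12+\eta$ is negligible.
\end{corollary}

\subsection{Discussion and Future Directions}

Our bounds have three limitations. First, they require a monotone schedule. Schedules that move back and forth many times include the quantum approximate optimization algorithm at large depth, about which we prove nothing. Second, the time bound is $q^{-1/2+\eps}$, while the bound on the success probability is only $e^{-\omega(k)}$. For $k=\Theta(\log n)$, this excludes polynomially many repetitions but not quasipolynomially many. Third, we bound the density of the measured set. We do not exclude that classical post-processing could extract information about a planted clique from it.

It would be interesting to know whether the true time on $G(n,1/2)$ is $q^{-1/2+o(1)}$, or whether it is as large as the time $q^{-1+o(1)}$ of random guessing.

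\section{Auxiliary Results}\label{sec:aux}

Until the end of Section~\ref{sec:pfgap}, Assumption~\ref{ass} holds, $r,\eps\in(0,1)$ are fixed, and $n$ is large. If $p_r=0$ then $V\le r$ everywhere and there is nothing to prove. So we assume $0<p\le n^{-2\eps k}$; the upper bound follows from the hypotheses of either theorem. Set
\[
s_*=\frac1{1+r+\eps}\ge\frac13,\qquad\delta=\frac{\eps^2}{24},\qquad u_0=\frac\eps4\,k\log n,\qquad u_1=\frac12\log\frac{\rho^k}p .
\]
Then $\Delta=u_1-u_0$ satisfies
\begin{equation}\label{eq:Delta}
e^{-\Delta}=n^{\eps k/4}(\log n)^{k/2}p^{1/2}\le n^{\eps k/2}p^{1/2}\le n^{-\eps k/2}.
\end{equation}

The first two lemmas compare the density and the overlap with the kinetic energy. They are proved in Section~\ref{sec:pfwell}.

\begin{lemma}\label{lem:core}
We have $\pm V\preceq D+o(1)$ and $V\preceq rD+\one_{\cT}+o(1)$.
\end{lemma}

\begin{lemma}\label{lem:w}
The functions in \eqref{eq:w} have the following properties.
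\begin{itemize}
\item[(a)] $u\ge u_1$ on $\cT$, and $\E\,w(X)^2\le2^k$.
\item[(b)] $D\succeq\dfrac{2u}{k\log n}-o(1)$.
\item[(c)] $\|wBw^{-1}\|\le2$. If $\varphi$ is a $1$-Lipschitz function of $u$, then $\Re(e^\varphi Be^{-\varphi})\preceq B+\sqrt{2\rho}$.
\end{itemize}
\end{lemma}

Together they give the well.

\begin{proposition}\label{prop:well}
For every $s\in[0,s_*]$, the operator $H(s)$ has a $\delta$-well between $u_0$ and $u_1$.
\end{proposition}

\begin{proof}
For $s\le s_*$ we have $1-s-sr\ge s_*\eps\ge\eps/3$. By Lemma~\ref{lem:core} and Lemma~\ref{lem:w}(a),
\[
H(s)\succeq(1-s-sr)D-\one_\cT-o(1)\succeq\tfrac\eps3D-\one\{u\ge u_1\}-o(1).
\]
By Lemma~\ref{lem:w}(b), $D\succeq\frac\eps2\one\{u>u_0\}-o(1)$. Since $\eps^2/6=4\delta$, this proves \eqref{eq:well}.
\end{proof}

Let $\chi=\one\{u>(u_0+u_1)/2\}$ be the indicator of the far side of the barrier. By Lemma~\ref{lem:w}(a) and Markov's inequality,
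\begin{equation}\label{eq:init}
\|\chi\psi_0\|^2\le2^ke^{-(u_0+u_1)}\le2^kn^{-\eps k/2},
\end{equation}
which is negligible. The next result, proved in Section~\ref{sec:pftun}, converts depth into a tunneling amplitude.

\begin{proposition}\label{prop:tun}
Let $s\le s_*$, $H=H(s)$, $\Pi=\one\{H\le2\delta\}$ and $\Pi_-=\one\{H\le-2\delta\}$. Then
\[
\|\Pi\chi H(1-\chi)\Pi\|\le2\delta^{-1}e^{-\Delta}\qquad\text{and}\qquad\|(1-\chi)\Pi_-\|\le\delta^{-1/2}e^{-\Delta/2}.
\]
\end{proposition}

The last two results control changes of energy. They are proved in Section~\ref{sec:pfen}.

\begin{lemma}\label{lem:loc}
For every fixed $L>0$ and for $O\in\{B,V\}$,
\[
\sup_{\alpha,\beta\in[-L,L]}\big\|e^{k(\alpha B+\beta V)}\,O\,e^{-k(\alpha B+\beta V)}-O\big\|=o(1).
\]
\end{lemma}

\begin{proposition}\label{prop:energy}
Let $\psi_t$ evolve under a schedule $s(t)$. For $t\in[t_0,t_1]$, let $F_t=\alpha_tB+\beta_tV+\gamma_t$ commute with $H(s(t))$. Assume that the coefficients are real and Lipschitz, that $|\alpha_t|,|\beta_t|\le2$ and $\int(|\alpha_t'|+|\beta_t'|)\,dt\le2$, and that $F_t'\preceq o(1)\,(|\alpha_t'|+|\beta_t'|)$ for almost every $t$. Then for every fixed $L>0$,
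\[
\ip{\psi_{t_1},e^{LkF_{t_1}}\psi_{t_1}}\le e^{o(k)}\,\ip{\psi_{t_0},e^{LkF_{t_0}}\psi_{t_0}}.
\]
\end{proposition}

\section{Proof of Lemmas \ref{lem:core} and \ref{lem:w} - Kinetic Energy Bounds}\label{sec:pfwell}

For a function $g$ on $\Omega$, write $\E_ig$ for its average over the $N$ values of $x_i$ with the other coordinates fixed. Thus $P_igP_i=(\E_ig)P_i$. We start with two elementary facts.

The first says that a rare event for one coordinate costs kinetic energy. If $0\le m\le1$ and $\E_im\le\xi$ everywhere, then
\begin{equation}\label{eq:rare}
m\preceq1-P_i+2\sqrt\xi .
\end{equation}
Indeed $\|\sqrt mP_i\|\le\sqrt\xi$. So for a unit vector $\phi$ we have $\|\sqrt m\phi\|\le\|(1-P_i)\phi\|+\sqrt\xi$. Both of these norms are at most $1$, so the first squared exceeds the second squared by at most $2\sqrt\xi$.

The second is the only way in which coherence is used. Put $\kappa^2=2(1/k+\tau)=o(1)$. If the real numbers $(c_j)_{j\ne i}$ do not depend on $x_i$, then
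\begin{equation}\label{eq:coh}
\E_i\Big(\sum_{j\ne i}c_jW_{x_ix_j}\Big)^2\le\frac1N\sum_{j,l\ne i}c_jc_l(W^2)_{x_jx_l}\le\frac nN(1+\tau k)\sum_jc_j^2\le\kappa^2k\sum_jc_j^2 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Let $M=M(x)$ be the $k\times k$ matrix $(W_{x_ix_j})$, and let
\[
\ell_i(x)=k^{-3}\sum_j\big((M^2)_{ij}\big)^2 .
\]
The term $j=i$ of the sum is at most $k^2$. For $j\ne i$, apply \eqref{eq:coh} with $c_l=W_{x_lx_j}$ to get $\E_i((M^2)_{ij})^2\le\kappa^2k^2$. Hence $\E_i\ell_i\le1/k+\kappa^2\le2\kappa^2$.

Define the \emph{core} $J(x)=\{i:\ell_i(x)>\kappa\}$. By Markov's inequality, $\E_i\one\{i\in J\}\le2\kappa$. Averaging \eqref{eq:rare} over $i$ gives
\begin{equation}\label{eq:J}
|J|/k\preceq D+2\sqrt{2\kappa}.
\end{equation}

Next we show that the core carries almost all of the density. Let $M_0$ consist of the rows of $M$ outside $J$. Then
\[
\|M_0\|^4\le\|M_0M_0^\top\|_F^2\le\sum_{i\notin J}k^3\ell_i\le\kappa k^4 .
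\]
Let $U=\{x_i:i\in J\}$. Since $k^2V-S(U)=\one_{J^c}^\top M(\one+\one_J)$, we obtain
\[
\big|V-S(U)/k^2\big|\le2\|M_0\|/k\le2\kappa^{1/4}.
\]
We always have $|S(U)|\le k|J|\le k^2$. If $x\notin\cT$, then also $S(U)\le rk|J|$. Therefore, pointwise,
\[
|V|\le|J|/k+2\kappa^{1/4}\qquad\text{and}\qquad V\le r|J|/k+\one_\cT+2\kappa^{1/4}.
\]
Combining these with \eqref{eq:J} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:w}]
(a) On $\cT$, the term $I=[k]$ of \eqref{eq:w} equals $\rho^k/p$. Also $\E\Lambda_I(X)=1$ for every $I$, so $\E\,w(X)^2=(1+\rho)^k\le2^k$.

For the other two parts, let $w_i^2=\sum_{I\not\ni i}\rho^{|I|}\Lambda_I$. This function does not depend on $x_i$, and $1\le w_i\le w$. If $i\notin I$, then $\Lambda_I$ is the average of $\Lambda_{I\cup\{i\}}$ over the $n-|I|$ values of $x_i$ outside $x_I$. Keeping only $N$ of these values gives $\E_i\Lambda_{I\cup\{i\}}\le(n/N)\Lambda_I\le2\Lambda_I$. Summing over $I$,
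\begin{equation}\label{eq:mart}
\E_i\big[w^2/w_i^2-1\big]\le2\rho .
\end{equation}

(b) For fixed $x$, let $\nu$ be the probability distribution on subsets of $[k]$ with $\nu(I)=\rho^{|I|}\Lambda_I/w^2$. Let $m_i=\nu\{I\ni i\}=1-w_i^2/w^2$. We have $\Lambda_I\le1/\Pr\{X_I=x_I\}\le n^{|I|}$, and the entropy of $\nu$ is at most $k\log2$. Thus
\[
2u=\sum_I\nu(I)\log\big(\rho^{|I|}\Lambda_I\big)+\sum_I\nu(I)\log\frac1{\nu(I)}\le(\log n)\sum_im_i+k\log2 .
\]
Since $m_i\le w^2/w_i^2-1$, inequality \eqref{eq:mart} gives $\E_im_i\le2\rho$. By \eqref{eq:rare}, $\frac1k\sum_im_i\preceq D+2\sqrt{2\rho}$, and (b) follows.

(c) It suffices to prove both statements with $P_i$ in place of $B$. We may work in a single block of $P_i$, consisting of $N$ tuples that agree outside coordinate $i$. On this block, $P_i$ has all entries equal to $1/N$. Write $w=w_i(1+h)$ with $h\ge0$. By \eqref{eq:mart}, $\E_i(1+h)^2\le1+2\rho$, and hence $\E_ih^2\le2\rho$.

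The block of $wP_iw^{-1}$ has rank one, and its norm is
\[
\big(\E_i(1+h)^2\big)^{1/2}\big(\E_i(1+h)^{-2}\big)^{1/2}\le\sqrt{1+2\rho}\le2 .
\]
The $(x,x')$ entry of $\Re(e^\varphi P_ie^{-\varphi})-P_i$ is $(\cosh(\varphi(x)-\varphi(x'))-1)/N$. It is nonnegative and at most
\[
\frac{\cosh(u(x)-u(x'))-1}N=\frac{(h(x)-h(x'))^2}{2N(1+h(x))(1+h(x'))}\le\frac{h(x)+h(x')}{2N}.
\]
The matrix with the last expression as its entries has norm at most $(\E_ih^2)^{1/2}\le\sqrt{2\rho}$.
\end{proof}

\section{Proof of Proposition \ref{prop:tun} - Tunneling}\label{sec:pftun}

We use the following form of the Agmon estimate, which applies to a whole spectral subspace at once.

\begin{lemma}\label{lem:agmon}
Let $H$ be Hermitian on $\ell^2(\Omega)$. Let $\varphi$ be a real function that vanishes on $Z\subseteq\Omega$, and suppose that $\Re(e^\varphi He^{-\varphi})\succeq\lambda+\delta-\one_Z$. Then $\|e^\varphi\one\{H\le\lambda\}\|\le\delta^{-1/2}$.
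\end{lemma}

\begin{proof}
Let $Y=e^\varphi\one\{H\le\lambda\}$ and $\theta=\|Y\|$, which we may assume to be positive. Choose unit vectors $\xi,\zeta$ with $Y\xi=\theta\zeta$ and $Y^*\zeta=\theta\xi$. Then $\xi$ lies in the range of $\one\{H\le\lambda\}$. From $e^\varphi He^{-\varphi}Y=YH$ we get
\[
\theta\ip{\zeta,e^\varphi He^{-\varphi}\zeta}=\ip{\zeta,YH\xi}=\theta\ip{\xi,H\xi}\le\theta\lambda .
\]
The hypothesis now gives $\delta\le\|\one_Z\zeta\|^2$. Since $\varphi=0$ on $Z$, we have $\one_Z\zeta=\one_Z\xi/\theta$. So $\delta\le\theta^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tun}]
Let $\varphi$ be any $1$-Lipschitz function of $u$. It commutes with $V$, and $\sqrt{2\rho}\le\delta/2$. So Proposition~\ref{prop:well} and Lemma~\ref{lem:w}(c) give
\begin{equation}\label{eq:conj}
\Re(e^\varphi He^{-\varphi})\succeq4\delta\,\one\{u>u_0\}-\one\{u\ge u_1\}-\delta .
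\end{equation}

First take $\varphi=\max\{0,\min\{u-u_0,u_1-u\}\}$ and $Z=\{u\le u_0\}\cup\{u\ge u_1\}$. The right side of \eqref{eq:conj} is at least $3\delta-\one_Z$. Lemma~\ref{lem:agmon} with $\lambda=2\delta$ gives $\|e^\varphi\Pi\|\le\delta^{-1/2}$. If $\chi(x)=1$ and $\chi(x')=0$, then $\varphi(x)\ge u_1-u(x)$ and $\varphi(x')\ge u(x')-u_0$, so
\[
e^{-\varphi(x)-\varphi(x')}\le e^{-\Delta}\,w(x)/w(x').
\]
Also $\chi H(1-\chi)=-(1-s)\chi B(1-\chi)$, and $B$ has nonnegative entries. Comparing entries,
\[
\|e^{-\varphi}\chi H(1-\chi)e^{-\varphi}\|\le e^{-\Delta}\|wBw^{-1}\|\le2e^{-\Delta}.
\]
Multiplying by $\Pi e^\varphi$ on the left and by $e^\varphi\Pi$ on the right proves the first bound.

Now take $\varphi=\max\{0,u_1-u\}$ and $Z=\{u\ge u_1\}$. The right side of \eqref{eq:conj} is at least $-\delta-\one_Z$. Lemma~\ref{lem:agmon} with $\lambda=-2\delta$ gives $\|e^\varphi\Pi_-\|\le\delta^{-1/2}$. Since $\varphi\ge\Delta/2$ wherever $\chi=0$, the second bound follows.
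\end{proof}

\section{Proof of Lemma \ref{lem:loc} and Proposition \ref{prop:energy} - Energy Tails}\label{sec:pfen}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
Let $F=k(\alpha B+\beta V)$ with $|\alpha|,|\beta|\le1$, and write $O(t)=e^{tF}Oe^{-tF}$ for any operator $O$. It suffices to treat $t\in[0,L]$. The map $O\mapsto O(t)$ is multiplicative, and $\frac d{dt}O(t)=[F,O](t)$. Let $\omega_{ij}$ be the diagonal operator $W_{x_ix_j}$, and define
\[
f_1(t)=\max_i\|P_i(t)\|,\qquad f_2(t)=\max_{i\ne j}\|\omega_{ij}(t)\|,\qquad f_3(t)=\max_ik\big\|[V,P_i](t)\big\| .
\]
We have $[F,B]=\beta k[V,B]$ and $[F,V]=\alpha k[B,V]$. So the derivatives of $B(t)$ and $V(t)$ have norm at most $f_3(t)$, and it is enough to show that $f_3=o(1)$ on $[0,L]$.

\emph{Differential inequalities.} The projection $P_l$ commutes with $\omega_{ij}$ unless $l\in\{i,j\}$. Hence
\[
[F,\omega_{ij}]=\alpha[P_i+P_j,\omega_{ij}]\qquad\text{and}\qquad k[V,P_i]=\frac2k\Big[\sum_{j\ne i}\omega_{ij},\,P_i\Big].
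\]
By \eqref{eq:coh} with all $c_j=1$, we have $\|(\sum_{j\ne i}\omega_{ij})P_i\|\le\kappa k$. Thus $f_3(0)\le4\kappa$.

The projections $P_i$ do not commute with each other, but their commutators are easy to handle. Let $R_{jl}$ exchange coordinates $j$ and $l$. Each transposition of $[n]$ acts on $\Omega$ by relabeling vertices, and this action commutes with $P_i$. Sorting the transpositions by how many vertices of the tuple they move, their sum equals
\[
\sum_j(NP_j-1)+\sum_{j<l}R_{jl}+\binom{n-k}2 .
\]
Since $R_{jl}$ commutes with $P_i$ when $i\notin\{j,l\}$, it follows that
\[
\Big[\sum_jP_j,\,P_i\Big]=-\frac1N\sum_{j\ne i}[R_{ij},P_i].
\]
Each $R_{ij}$ is unitary and commutes with $F$. Altogether, for almost every $t$,
\begin{equation}\label{eq:ode}
f_1'\le f_3+\frac{2k}Nf_1,\qquad f_2'\le4f_1f_2,\qquad f_3\le4f_1f_2,
\end{equation}
with $f_1(0)=1$, $f_2(0)\le1$ and $f_3(0)\le4\kappa$.

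\emph{Bootstrap.} For any $O$, the function $z\mapsto e^{zF}Oe^{-zF}$ is entire, and its norm depends only on $\Re z$. By the three-lines theorem, $t\mapsto\|O(t)\|$ is log-convex. Hence $f_3$ is log-convex.

Let $\Theta$ be the largest $t\le L$ such that $f_1\le2$ on $[0,t]$. Put $M=e^{8L}$ and $h=1/(100M)$. By \eqref{eq:ode}, $f_2\le M$ on $[0,\Theta]$. As long as $f_1\le4$ and $f_2\le2M$, we have $f_1'\le40M$ and $f_2'\le32M$. So these two bounds persist on $[\Theta,\Theta+h]$, and $f_3(\Theta+h)\le32M$. By log-convexity, for all $t\le\Theta$,
\[
f_3(t)\le32M\,(4\kappa)^{h/(L+h)}=o(1).
\]
The first inequality in \eqref{eq:ode} now gives $f_1\le1+o(1)$ on $[0,\Theta]$. For large $n$ this forces $\Theta=L$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Let $\phi_t=e^{LkF_t/2}\psi_t$. Since $F_t$ commutes with the Hamiltonian, the motion of $\psi_t$ does not contribute to the derivative of $\|\phi_t\|^2$. By Duhamel's formula,
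\[
\frac d{dt}\|\phi_t\|^2=Lk\int_{-1/2}^{1/2}\ip{\phi_t,\,e^{yLkF_t}F_t'e^{-yLkF_t}\phi_t}\,dy .
\]
By Lemma~\ref{lem:loc}, the conjugated operator differs from $F_t'$ by at most $o(1)(|\alpha_t'|+|\beta_t'|)$ in norm. The derivative is therefore at most $o(k)(|\alpha_t'|+|\beta_t'|)\|\phi_t\|^2$. Gr\"onwall's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main} - The Runtime}

Write $H_t=H(s(t))$, and let $t_*$ be the first time at which $s(t)=s_*$.

\paragraph{Step 1: the energy stays low.}
By Lemma~\ref{lem:core}, $H'(s)=-D-V\preceq o(1)$. The schedule is nondecreasing, so Proposition~\ref{prop:energy} applies to $F_t=H_t$. Since $H_0\psi_0=0$, it gives $\ip{\psi_t,e^{LkH_t}\psi_t}\le e^{o(k)}$ for every fixed $L$. By Markov's inequality,
\begin{equation}\label{eq:step1}
\sup_t\big\|\one\{H_t>\delta/2\}\psi_t\big\|\quad\text{is negligible.}
\end{equation}

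\paragraph{Step 2: the state stays in the well.}
Fix a smooth compactly supported function $f:\mathbb R\to[0,1]$ that equals $1$ on $[-1,\delta]$ and vanishes on $[2\delta,\infty)$. Let $Q(s)=\frac d{ds}f(H(s))$. We first show that
\begin{equation}\label{eq:Q}
\sup_t\|Q(s(t))\psi_t\|\quad\text{is negligible.}
\end{equation}
Fix $s$, write $H=H(s)$ and $H'=H'(s)$, and put $\Pi_0=\one\{H\le\delta/2\}$ and $\Pi_1=\one\{H>\delta\}$. Writing $f$ as a Fourier integral shows that $\|Q\|\le C_f\|H'\|\le2C_f$, where $C_f$ depends only on $f$. In view of \eqref{eq:step1}, it is enough to show that $\|Q\Pi_0\|$ is negligible.

In an eigenbasis of $H$, the entries of $Q$ are those of $H'$ multiplied by the divided differences $(f(\lambda)-f(\lambda'))/(\lambda-\lambda')$. When $\lambda'\le\delta/2$ we have $f(\lambda')=1$, and the divided difference vanishes unless $\lambda>\delta$. Therefore
\[
Q\Pi_0=-(1-f(H))\int_0^\infty e^{-yH}\,\Pi_1H'\Pi_0\,e^{yH}\,dy,
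\]
and $\|Q\Pi_0\|\le\frac2\delta\|\Pi_1H'\Pi_0\|$. For every fixed $L$, Lemma~\ref{lem:loc} gives
\[
\|\Pi_1H'\Pi_0\|\le e^{-Lk\delta}\,\big\|e^{LkH}H'e^{-LkH}\big\|\,e^{Lk\delta/2}\le3e^{-Lk\delta/2}.
\]
This proves \eqref{eq:Q}.

Now let $\phi_t=f(H_t)\psi_t$ and $m(t)=\|\chi\phi_t\|^2$. Then $\phi_t'=-\mathrm iH_t\phi_t+s'(t)Q(s(t))\psi_t$. The number $\ip{\chi\phi_t,H_t\chi\phi_t}$ is real, so
\[
m'(t)\le2\big|\ip{\phi_t,\chi H_t(1-\chi)\phi_t}\big|+2s'(t)\|Q(s(t))\psi_t\| .
\]
The vector $\phi_t$ has norm at most $1$ and lies in the range of $\one\{H_t\le2\delta\}$. Applying Proposition~\ref{prop:tun} for $t\le t_*$ and integrating,
\[
m(t_*)\le\|\chi\psi_0\|^2+4\delta^{-1}Te^{-\Delta}+2\sup_t\|Q(s(t))\psi_t\| .
\]
By \eqref{eq:T} and \eqref{eq:Delta}, $Te^{-\Delta}\le n^{-\eps k/2}$. Together with \eqref{eq:init} and \eqref{eq:Q}, this shows that $m(t_*)$ is negligible.

Let $\Pi_-=\one\{H(s_*)\le-2\delta\}$. Since $\Pi_-\psi_{t_*}=\Pi_-\phi_{t_*}$, the second bound of Proposition~\ref{prop:tun} shows that
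\begin{equation}\label{eq:step2}
\|\Pi_-\psi_{t_*}\|\le\sqrt{m(t_*)}+\|\Pi_-(1-\chi)\|\quad\text{is negligible.}
\end{equation}

\paragraph{Step 3: the rest of the schedule.}
For $t\ge t_*$, let $\Gamma_t=(1-s(t))/s(t)$, which decreases from $r+\eps$ to $0$. Put
\[
F_t=\Gamma_tB+V=\Gamma_t-H_t/s(t).
\]
This operator commutes with $H_t$, and $F_t'=\Gamma_t'B\preceq0$ because $B\succeq0$. On the range of $1-\Pi_-$ we have $F_{t_*}\preceq r+\eps+6\delta\le r+\frac54\eps$, while $\|F_{t_*}\|\le3$. Hence, for every fixed $L$ and large $n$, \eqref{eq:step2} gives
\[
\ip{\psi_{t_*},e^{LkF_{t_*}}\psi_{t_*}}\le e^{Lk(r+5\eps/4)}+e^{3Lk}\|\Pi_-\psi_{t_*}\|^2\le2e^{Lk(r+5\eps/4)}.
\]
Finally $F_T=V$. By Proposition~\ref{prop:energy} and Markov's inequality,
\[
\big\|\one\{V\ge r+2\eps\}\psi_T\big\|^2\le e^{-3\eps Lk/4+o(k)}.
\]
Since $L$ is arbitrary, the proof is complete. \qed

\section{Proof of Theorem \ref{thm:gap} - The Spectral Gap}\label{sec:pfgap}

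We work with functions on $k$-sets, a subspace that $\chi$ preserves. The Johnson graph is connected. So for $s<1$, the Perron--Frobenius theorem gives a unique positive unit ground state $\phi(s)$, which is continuous in $s$. Let $E(s)$ be its energy.

Testing with $\psi_0$ and using Lemma~\ref{lem:core} gives $E(s)\le o(1)\le2\delta$. Testing with a $k$-set of density at least $r+2\eps$ gives
\[
E(s_*)\le(1-s_*)-s_*(r+2\eps)=-s_*\eps\le-2\delta .
\]
Thus $\|(1-\chi)\phi(s_*)\|=o(1)$ by Proposition~\ref{prop:tun}, whereas $\|\chi\phi(0)\|=o(1)$ by \eqref{eq:init}. By continuity there is $s\le s_*$ at which $\phi=\phi(s)$ has $\|\chi\phi\|^2=1/2$.

The unit vector $\phi'=(2\chi-1)\phi$ is orthogonal to $\phi$. Using $(H(s)-E(s))\phi=0$ and Proposition~\ref{prop:tun},
\[
\mathrm{gap}(s)\le\ip{\phi',(H(s)-E(s))\phi'}=-4\ip{\chi\phi,H(s)(1-\chi)\phi}\le8\delta^{-1}e^{-\Delta}.
\]
By \eqref{eq:Delta}, this is at most $n^{\eps k}p^{1/2}$ for large $n$. \qed

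\section{Proof of the Random Graph Results}

For $y\ne y'$, the entry $(W^2)_{yy'}$ is a sum of at most $n$ independent uniform signs, plus at most $K$ further terms. By Hoeffding's inequality and a union bound, with high probability $\tau\le(K+3\sqrt{n\log n})/n$. So Assumption~\ref{ass} holds uniformly for $c\log n\le k\le k_{\max}$.

It remains to bound $p_r$, which we do by the first moment method. Note that $\E p_r$ is the probability that a fixed $k$-set $z$ lies in $\cT_r$. The probability that $z$ contains exactly $i$ planted vertices is at most $\binom ki(K/n)^i$, with the convention $0^0=1$.

\begin{lemma}\label{lem:count}
For every $\gamma\in(0,1)$ there is $\eta\in(0,1)$ such that $\E p_{1-\eta}\le(k+1)2^kq^{1-\gamma}$ for all $k\ge2$.
\end{lemma}

\begin{proof}
Suppose that $U\subseteq z$ and $S(U)>(1-\eta)k|U|$. Then $|U|>(1-\eta)k$, and $U$ contains at most $\eta k^2/4$ non-edges. So $z$ contains at most $2\eta k^2$ non-edges.

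We split according to $i$. Each $i\ge(1-\gamma)k$ contributes at most $2^k(K/n)^{(1-\gamma)k}\le2^kq^{1-\gamma}$. If $i<(1-\gamma)k$, then $z$ contains $M_i=\binom k2-\binom i2\ge\gamma k^2/4$ pairs whose edges are independent fair coin flips. At most a fraction $8\eta/\gamma$ of them can be non-edges. For $\eta$ small in terms of $\gamma$, the entropy bound for binomial tails shows that this has probability at most $2^{-(1-\gamma)M_i}$. The contribution of $i$ is then at most
\[
2^k\big[(K/n)^i\,2^{-M_i}\big]^{1-\gamma}.
\]
The expression in brackets is log-convex in $i$. It is therefore largest at $i=0$ or $i=k$, and so is at most $q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clique}]
For large $n$ we have $q\le n^{-ck/4}$. Apply Lemma~\ref{lem:count} with $\gamma=\eps/2$, and set $r=1-\eta$. By Markov's inequality, $p_r>q^{1-\eps}$ has probability at most $(k+1)2^kq^{\eps/2}$. The sum of these bounds over $k\ge c\log n$ tends to $0$. So with high probability $p_r\le q^{1-\eps}$ for all $k$ in our range.

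Let $\eps'=\min\{\eta/3,c\eps/16\}$. Then $n^{\eps'k}\le q^{-\eps/4}$, and so
\[
n^{-\eps'k}p_r^{-1/2}\ge q^{-1/2+3\eps/4}\ge1+n^2q^{-1/2+\eps}.
\]
A $k$-clique has density $1-1/k\ge r+2\eps'$. The first claim follows from Theorem~\ref{thm:main} with $\eps'$ in place of $\eps$, and the change of time in Section~\ref{sec:norm}. By Theorem~\ref{thm:gap}, the gap of $\widehat H$ at some $\sigma<1$ is at most $n^2q^{1/2-3\eps/4}\le q^{1/2-\eps}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Take $r=\eta$. The probability that $z$ has at least $\eta k/2$ planted vertices is at most $2^kn^{-c\eta k/2}$. Otherwise, the planted pairs contribute at most $\eta k|U|/2$ to $S(U)$, for every $U\subseteq z$. The event $S(U)>\eta k|U|$ then requires a sum of at most $|U|^2/2$ independent signs to exceed $\eta k|U|/4$. By Hoeffding's inequality, this has probability at most $e^{-\eta^2k^2/16}$. A union bound over $U$ gives
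\[
\E p_\eta\le2^{k+1}n^{-c_2k},\qquad c_2=c\eta^2/16 .
\]
So with high probability $p_\eta\le n^{-c_2k/2}$ for all $k$ in our range. Apply Theorem~\ref{thm:main} with $\eps=\min\{\eta/4,c_2/8\}$, and take $c_1=c_2/16$. Except with negligible probability, the output has $V<3\eta/2$. Its edge density is $\frac12+\frac k{2(k-1)}V$, which is then below $\frac12+\eta$.
\end{proof}

\appendix
\section{Proof of Remark \ref{rem:tight}}\label{app:tight}

\begin{proposition}
Let $k=\lceil\log n\rceil$. Let $W$ equal $1$ on pairs of distinct vertices of a fixed $k$-set $z_*$, and $0$ elsewhere. Then Assumption~\ref{ass} holds, and $p_r\le n^{-(r-o(1))k}$ for every fixed $r$. Some schedule for $H$ of duration $n^{(1/2+o(1))k}$ outputs $z_*$ with probability $1-o(1)$.
\end{proposition}

Taking $r$ near $1$ and $\eps$ small shows that the exponent $1/2$ in \eqref{eq:T} cannot be replaced by any larger constant.

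\begin{proof}
We have $\tau\le k/n$. A member of $\cT_r$ has more than $rk$ vertices in $z_*$, so $p_r\le2^k(k/n)^{rk}$.

For $0\le j\le k$, let $e_j$ be the normalized indicator of $\{z:|z\cap z_*|=j\}$. The span of these vectors is invariant under $H(s)$ and contains $\psi_0$, and $\|\psi_0-e_0\|=o(1)$. In this basis $H(s)$ is tridiagonal. Its off-diagonal entries are $-(1-s)t_j$ for $0\le j<k$, where
\[
t_j=\frac{(k-j)\sqrt{(j+1)(n-2k+j+1)}}{kN}\in\Big[\frac1{2k\sqrt n},\ 2\sqrt{k/n}\Big].
\]
Its diagonal entries are $E_j(s)+O(k/n)$, where $E_j(s)=(1-s)j/k-sj(j-1)/k^2$.

At $s_c=k/(2k-1)$ we have $E_j=s_cj(k-j)/k^2$. For $|s-s_c|\le n^{-1/4}$, it follows that $E_0=0$, that $E_k=O(n^{-1/4})$, and that every other $E_j$ is at least $1/(5k)$. The perturbation of $\operatorname{diag}(E_j)$ has norm $O(\sqrt{k/n})=o(n^{-1/4})$. By standard perturbation theory, the two lowest eigenvectors $\phi_0,\phi_1$ span a space within $o(1)$ of $\operatorname{span}\{e_0,e_k\}$. Moreover the positive ground state $\phi_0$ is within $o(1)$ of $e_0$ at the left end of this interval, and within $o(1)$ of $e_k$ at the right end.

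By continuity, at some $s$ in the interval we have $\phi_0=(e_0+e_k)/\sqrt2+o(1)$, and hence $\phi_1=\pm(e_0-e_k)/\sqrt2+o(1)$. Let $\lambda_0<\dots<\lambda_k$ be the eigenvalues of the tridiagonal matrix at this $s$. Evolution for time $\pi/(\lambda_1-\lambda_0)$ sends $e_0$ to $e_k$, up to a phase and an error $o(1)$. The schedule jumps to $s$, waits for this time, and jumps to $1$. The jumps can be replaced by arbitrarily short ramps.

To bound the waiting time, compute the $(0,k)$ entry of the resolvent by Cramer's rule and take its residue at $\lambda_0$. This gives
\[
\ip{e_0,\phi_0}\ip{e_k,\phi_0}\prod_{l=1}^k(\lambda_l-\lambda_0)=\prod_{j=0}^{k-1}(1-s)t_j .
\]
Each $\lambda_l-\lambda_0$ is at most $2$, and $1-s\ge1/3$. Hence $\lambda_1-\lambda_0\ge(12k\sqrt n)^{-k}=n^{-(1/2+o(1))k}$.
\end{proof}

\begin{thebibliography}{vDMV01}\small

\bibitem[AW15]{AW} J.~Adame and S.~Warzel. Exponential vanishing of the ground-state gap of the quantum random energy model via adiabatic quantum computing. \emph{J. Math. Phys.} 56, 2015.

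\bibitem[Agm82]{Agmon} S.~Agmon. \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}. Princeton University Press, 1982.

\bibitem[AKS98]{AKS} N.~Alon, M.~Krivelevich, and B.~Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures Algorithms} 13, 1998.

\bibitem[AKR10]{AKR} B.~Altshuler, H.~Krovi, and J.~Roland. Anderson localization makes adiabatic quantum optimization fail. \emph{Proc. Natl. Acad. Sci. USA} 107, 2010.

\bibitem[AKL16]{AKL} I.~Arad, T.~Kuwahara, and Z.~Landau. Connecting global and local energy distributions in quantum spin models on a lattice. \emph{J. Stat. Mech.}, 2016.

\bibitem[BFK+13]{BFKSZ} V.~Bapst, L.~Foini, F.~Krzakala, G.~Semerjian, and F.~Zamponi. The quantum adiabatic algorithm applied to random optimization problems: the quantum spin glass perspective. \emph{Phys. Rep.} 523, 2013.

\bibitem[BS12]{BS} V.~Bapst and G.~Semerjian. On quantum mean-field models and their quantum annealing. \emph{J. Stat. Mech.}, 2012.

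\bibitem[BGJ20]{BGJ} G.~Ben Arous, R.~Gheissari, and A.~Jagannath. Algorithmic thresholds for tensor PCA. \emph{Ann. Probab.} 48, 2020.

\bibitem[BWZ20]{BWZ} G.~Ben Arous, A.~S.~Wein, and I.~Zadik. Free energy wells and overlap gap property in sparse PCA. In \emph{COLT}, 2020.

\bibitem[BHMT02]{BHMT} G.~Brassard, P.~H{\o}yer, M.~Mosca, and A.~Tapp. Quantum amplitude amplification and estimation. \emph{Contemp. Math.} 305, 2002.

\bibitem[CFC+21]{Callison} A.~Callison, M.~Festenstein, J.~Chen, L.~Nita, V.~Kendon, and N.~Chancellor. Energetic perspective on rapid quenches in quantum annealing. \emph{PRX Quantum} 2, 2021.

\bibitem[CMZ25]{CMZ} Z.~Chen, E.~Mossel, and I.~Zadik. Almost-linear planted cliques elude the Metropolis process. \emph{Random Structures Algorithms} 66, 2025.

\bibitem[CFGG02]{CFGG} A.~M.~Childs, E.~Farhi, J.~Goldstone, and S.~Gutmann. Finding cliques by quantum adiabatic evolution. \emph{Quantum Inf. Comput.} 2, 2002. arXiv:quant-ph/0012104.

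\bibitem[CGW89]{CGW} F.~R.~K.~Chung, R.~L.~Graham, and R.~M.~Wilson. Quasi-random graphs. \emph{Combinatorica} 9, 1989.

\bibitem[CT73]{CT} J.~M.~Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34, 1973.

\bibitem[vDMV01]{vDMV} W.~van Dam, M.~Mosca, and U.~Vazirani. How powerful is adiabatic quantum computation? In \emph{FOCS}, 2001.

\bibitem[FGG20]{FGG} E.~Farhi, D.~Gamarnik, and S.~Gutmann. The quantum approximate optimization algorithm needs to see the whole graph: a typical case. arXiv:2004.09002.

\bibitem[FGGN08]{FGGN} E.~Farhi, J.~Goldstone, S.~Gutmann, and D.~Nagaj. How to make the quantum adiabatic algorithm fail. \emph{Int. J. Quantum Inf.} 6, 2008.

\bibitem[FGGS00]{FGGS} E.~Farhi, J.~Goldstone, S.~Gutmann, and M.~Sipser. Quantum computation by adiabatic evolution. arXiv:quant-ph/0001106.

\bibitem[GZ19]{GZ} D.~Gamarnik and I.~Zadik. The landscape of the planted clique problem: dense subgraphs and the overlap gap property. arXiv:1904.07174.

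\bibitem[GM75]{GM} G.~R.~Grimmett and C.~J.~H.~McDiarmid. On colouring random graphs. \emph{Math. Proc. Cambridge Philos. Soc.} 77, 1975.

\bibitem[HDK26]{HDK} V.~Havlicek, J.~Docter, and S.~Khot. Planted cliques and quantum symmetry-adapted measurements. arXiv:2609.40310.

\bibitem[Jer92]{Jerrum} M.~Jerrum. Large cliques elude the Metropolis process. \emph{Random Structures Algorithms} 3, 1992.

\bibitem[JKKM08]{JKKM} T.~J\"org, F.~Krzakala, J.~Kurchan, and A.~C.~Maggs. Simple glass models and their quantum annealing. \emph{Phys. Rev. Lett.} 101, 2008.

\bibitem[Kar76]{Karp} R.~M.~Karp. The probabilistic analysis of some combinatorial search algorithms. In \emph{Algorithms and Complexity: New Directions and Recent Results}, 1976.

\bibitem[MKB22]{MKB} A.~H.~Moosavian, S.~S.~Kahani, and S.~Beigi. Limits of short-time evolution of local Hamiltonians. \emph{Quantum} 6, 2022.

\bibitem[Rei04]{Reichardt} B.~W.~Reichardt. The quantum adiabatic optimization algorithm and local minima. In \emph{STOC}, 2004.

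\bibitem[YNL24]{YNL} C.~Yin, R.~Nandkishore, and A.~Lucas. Eigenstate localization in a many-body quantum system. arXiv:2405.12279.

\bibitem[Zhe26]{Zheng} Y.~Zheng. Vanilla adiabatic quantum optimization can have subexponential advantage. arXiv:2611.24035.

\end{thebibliography}
\end{document}
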